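\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\dv}{\,d\mathrm{vol}_g}

\begin{document}

\title{\bf Klein--Gordon solitons following a periodic timelike geodesic for all times}
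\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
We construct exact time-periodic solutions of the equation $-\e^2\Box_g u+V'(u)=0$ on a static spacetime with compact space sections. Each consists of one soliton of width $\e$ which follows a prescribed nondegenerate periodic timelike geodesic for all times. The result holds for almost every period and for all small $\e$ outside a set of density zero. It covers kinks in one-dimensional inhomogeneous media, solitons on arbitrary compact surfaces, and static four-dimensional spacetimes conformal to the Einstein cylinder. The proof is a Nash--Moser iteration. A localized dilation identity shows that the small eigenvalues of the linearized operator are monotone in $\e$, with no assumption on internal modes. An average over the period replaces the usual separation hypotheses on the spectrum.
\\[2mm]
2020 AMS subject classification: 35L71, 35B10, 35C08, 37K55, 58J45.

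\section{Introduction and main result}

We study the nonlinear Klein--Gordon equation
\begin{equation}\label{main}
-\e^2\Box_g u+V'(u)=0,\qquad u:\R\times\Sigma\to\R ,
\end{equation}
for a static metric $g=-\alpha^2dt^2+g_\Sigma$. Here $(\Sigma,g_\Sigma)$ is a smooth compact connected Riemannian manifold of dimension $d\le3$, possibly with boundary, $\alpha\in C^\infty(\Sigma)$ is positive, and
\[
\Box_gu=-\alpha^{-2}u_{tt}+\alpha^{-1}\operatorname{div}(\alpha\nabla u).
\]
We make two assumptions.
\begin{itemize}
\item[\bf(H1)] $V\in C^\infty(\R)$. The equation $-\Delta Q+V'(Q)=0$ has a nonconstant solution on $\R^d$, radial if $d\ge2$, which tends at infinity to a value $Q_\infty$ with $V'(Q_\infty)=0<V''(Q_\infty)$. The $L^2$-kernel of $L:=-\Delta+V''(Q)$ is spanned by $\pa_1Q,\dots,\pa_dQ$.
\item[\bf(H2)] Either $d\le2$, or $(\Sigma,\alpha^{-2}g_\Sigma)$ is the round sphere $S^3$.
\end{itemize}
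For $d=1$ the condition on the kernel is automatic, and we translate $Q$ so that $\int yQ'(y)^2dy=0$. In this case we also allow two different limits at $\pm\infty$, that is, a {\it kink}. Then $\Sigma$ must be an interval, and $Q_\infty$ means the left or the right limit according to the side. On $\pa\Sigma$ we impose $u=Q_\infty$. Assumption (H1) holds for the $\phi^4$ and sine-Gordon kinks. For $d=2,3$ it holds for the ground state of $V=u^2/2-u^4/4$, by \cite{We,Kw}.

The {\it geodesic hypothesis} states that, as $\e\to0$, a soliton of \eqref{main} moves along a timelike geodesic. We ask whether a soliton can stay on a bound orbit {\it for all times}. There are two obstacles.
\begin{itemize}
\item[($i$)] Tidal forces couple the soliton to the radiation and to its own internal modes. High harmonics of the orbital frequency resonate with them, and on a compact space the radiation returns to the soliton.
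\item[($ii$)] At high frequencies there are {\it small divisors}. The linearized equation has a potential of size $\e^{-2}$, and the eigenvalues of an arbitrary surface have no known separation properties.
\end{itemize}

The modulation theory of kinks goes back to McLaughlin and Scott \cite{MS} and was made rigorous by Stuart \cite{St1}. Stuart proved the geodesic hypothesis for stable non-topological solitons, on a given spacetime \cite{St2} and with self-gravitation \cite{St3}; see also Yang \cite{Ya}. For interfaces in Minkowski space, Jerrard \cite{Je} proved convergence to timelike minimal surfaces, and del Pino, Jerrard and Musso \cite{DJM} built solutions from expansions of arbitrary order. These theorems concern bounded time intervals. Results for long but finite times on Schr\"odinger solitons are in \cite{JFGS,BM}.

Solutions defined for all times are available when the motion is generated by a timelike Killing field, since the problem is then elliptic \cite{Ta}. The Riemannian analogue of our question, for the Allen--Cahn equation, is also elliptic and was solved by Pacard and Ritor\'e \cite{PR}. Nash--Moser and KAM methods give periodic solutions of wave equations near an equilibrium or an integrable model, on intervals, tori and Zoll manifolds \cite{CW,Bo,BB1,BBP,Ku}. They do not treat the singular limit considered here.

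In this paper we show that the geodesic hypothesis holds for all times along nondegenerate periodic geodesics, for suitably chosen solutions. To our knowledge no such solution of \eqref{main} was known for a bound orbit which is not generated by a symmetry.

Let us state the result precisely. A {\it $T$-periodic geodesic} is a timelike geodesic $\gamma=\{(t,q(t))\}$ in the interior of $\R\times\Sigma$, with $q$ nonconstant and $T$-periodic. It is an embedded closed curve in
\[
\cM:=\T\times\Sigma,\qquad \T:=\R/T\mathbb Z .
\]
Let $s$ be its proper time. The Jacobi operator on the normal bundle is
\[
J\xi:=\ddot\xi+\mathsf R\xi,\qquad \mathsf R\xi:=R(\xi,\dot\gamma)\dot\gamma .
\]
We call $\gamma$ {\it nondegenerate} if every element of $\ker J$ is the normal part $X^\perp$ of a Killing field $X$ of $\cM$ tangent to $\pa\cM$. One such field is always $\pa_t$.

A parallel orthonormal frame along $\gamma$ gives Fermi coordinates $(s,x)$, $|x|\le r_0$, on a tube around $\gamma$. They are subject to an identification $(s+\ell,x)\sim(s,Ox)$ with $O$ orthogonal, and $O=1$ if $d=1$. Fix a radial cut-off $\chi_0(x)$, equal to $1$ for $|x|\le r_0/2$ and supported in $|x|<r_0$. The soliton moving along $\gamma$ is
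\[
Q_\e:=\chi_0(x)\,Q(x/\e)+(1-\chi_0(x))\,Q_\infty .
\]

\begin{theorem}\label{thm}
Assume {\rm(H1)} and {\rm(H2)}. There is a set $\mathcal T\subset(0,\infty)$ of full measure, depending only on $g$, with the following property. Let $T\in\mathcal T$, let $\gamma$ be a nondegenerate $T$-periodic geodesic, and let $r\ge2$ be an integer. Then there are $\e_0,C>0$ and a set $\mathcal C\subset(0,\e_0)$ such that:
\begin{itemize}
\item[$(i)$] $\meas((0,\eta)\setminus\mathcal C)\le C\eta^r$ for all $\eta\le\e_0$;
\item[$(ii)$] for every $\e\in\mathcal C$, equation \eqref{main} has a smooth $T$-periodic solution $u_\e$, and $z:=u_\e-Q_\e$ satisfies, for all $t\in\R$,
\[
\|z(t)\|_{L^\infty}\le C\e,\qquad
\e^{-d}\int_\Sigma\big(z^2+\e^2z_t^2+\e^2|\nabla z|^2\big)\le C\e^2 .
\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
The conclusions $(i)$ and $(ii)$ hold in the following cases.

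1) The equation is $\e^2(u_{tt}-\Delta u)+u-u^3=0$ on any closed surface. The ground state travels at speed $v$ along any closed geodesic without nonzero periodic normal Jacobi fields, for almost every $v\in(0,1)$. On a surface of negative curvature every closed geodesic is allowed.

2) The equation is $\e^2(u_{tt}-u_{xx})+a(x)V'(u)=0$ on an interval, with $a$ smooth and positive. A kink oscillates in a well of $a$ according to $\dot q^2=1-a(q)/E^2$, for almost every $E$ at which the period satisfies $T'(E)\ne0$.
\end{corollary}

\begin{remark}
($i$) The operator $L$ may have negative eigenvalues, internal modes and a threshold resonance.
($ii$) We make no claim on the stability of $u_\e$, nor on the excluded values of $\e$ and $T$.
($iii$) General three-dimensional $\Sigma$ are not covered. Assumption (H2) is used only in Lemma \ref{ae}.
\end{remark}

\noindent{\large\bf Sketch of the proof.}
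Put $\mu:=\e^{-2}$. In section \ref{sec:app} we build an approximate solution $u_*$ with an error of arbitrarily high order, by an expansion of the kind used in \cite{DJM}. We then split the problem in two. The $(P)$-equation is \eqref{main} with a finite rank term added, which removes the degeneracy caused by the Killing fields. The finite dimensional $(Q)$-equation requires this term to vanish.

The $(P)$-equation is solved in section \ref{sec:P} by a Nash--Moser scheme with truncations in the time frequency, in the tradition of \cite{CW,Bo}. The scheme rests on an invertibility property (P3), proved in section \ref{sec:lin} from two facts.

The first fact answers ($i$): all small eigenvalues of the linearized operator increase with $\mu$. Excluding parameters by eigenvalue variation is a known method \cite{MM,BB2}. Here the derivative of the operator has no sign near the soliton. We correct it with a multiplier of Morawetz--Mourre type \cite{Mo}, which turns it into the energy in the rest frame of the soliton.

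The second fact answers ($ii$): there are thick layers of time frequencies across which solutions of the linearized equation decay. As in Berti and Bolle \cite{BB1}, we put the time average of the potential in the diagonal part and estimate the remainder between two small divisors. In \cite{BB1} this estimate comes from Sturm--Liouville asymptotics and a Diophantine condition. We obtain it from a Hilbert--Schmidt bound averaged over the period, which needs only Weyl's upper bound.

Finally, in section \ref{sec:Q}, the $(Q)$-equation follows from Noether's identities.
\\[2mm]
{\bf Notations:} $\la y\ra:=(1+|y|^2)^{1/2}$ and $\om:=2\pi/T$. The constants $c,C>0$ do not depend on $\e$ or on the truncation parameters. $O(N^{-\infty})$ means bounded by $C_pN^{-p}$ for every $p$.

\section{Construction of the approximate solution}\label{sec:app}

Let $\cH:=-\alpha\operatorname{div}(\alpha\nabla\,\cdot\,)$ and
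\[
F(u):=u_{tt}+\cH u+\mu\alpha^2V'(u)=\alpha^2\big(-\Box_gu+\mu V'(u)\big),\qquad
\la u,w\ra:=\int_\cM uw\,\alpha^{-2}\dv .
\]
Equation \eqref{main} is $F(u)=0$. Let $X$ be a Killing field tangent to $\pa\cM$, and let $u$ be smooth and equal to $Q_\infty$ on $\pa\cM$. Then $Xu=0$ on $\pa\cM$, and we have Noether's identity
\begin{equation}\label{noether}
\la F(u),Xu\ra=\int_\cM X\Big(\tfrac12g^{-1}(du,du)+\mu V(u)\Big)\dv=0 .
\end{equation}

In Fermi coordinates one has \cite{MaM}
\[
g_{00}=-1-\mathsf Rx\cdot x+O(|x|^3),\quad g_{0i}=O(|x|^2),\quad
g_{ij}=\delta_{ij}+\mathsf m_{ij}(s,x)+O(|x|^3),
\]
where $\mathsf m$ is a homogeneous quadratic polynomial in $x$, and $\mathsf m=0$ if $d=1$. Let $\Delta'_{\mathsf m}$ be the first variation of the Laplacian at the Euclidean metric in the direction $\mathsf m$. In the variable $y=x/\e$, to which $\nabla$ and $\Delta$ now refer,
\begin{equation}\label{box}
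-\e^2\Box_g=-\Delta+\e^2(\pa_s^2+\cB)+\e^3\mathcal R_\e,\qquad
\cB:=-(\mathsf Ry)\cdot\nabla-\Delta'_{\mathsf m}.
\end{equation}
Here $\mathcal R_\e$ is a second order operator in $(\pa_s,\nabla)$. Its coefficients and their derivatives are polynomially bounded in $y$ on the tube, and their Taylor coefficients in $\e$ are polynomials in $y$.

Let $\cS$ be the space of smooth functions of $(s,y)$ which respect the identification and are Schwartz in $y$, together with their $s$-derivatives. We write $O_\cS(\e^k)$ for a function on the tube whose derivatives in $\pa_s,\nabla,\e\pa_\e$ are all $O(\e^k\la y\ra^{-p})$ for every $p$.

By (H1), $Q-Q_\infty$ and its derivatives decay exponentially, and the essential spectrum of $L$ is positive. Let $\Pi_0$ be the projector on $\ker L$ and $\Pi_-$ the projector on the negative eigenspaces. Both have finite rank and Schwartz kernels, and $L$ is invertible on $\cS\cap\ker\Pi_0$. Moreover $\int\pa_iQ\,\pa_jQ=\kappa\delta_{ij}$ with $\kappa>0$.

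\begin{lemma}\label{jac}{\bf (The Jacobi operator)}
For every normal field $\xi(s)$ there is a Schwartz function $\vartheta_\xi$, depending linearly on the value $\xi(s)$ and smoothly on $s$, such that
\[
[\pa_s^2+\cB,\ \xi\cdot\nabla]\,Q=(J\xi)\cdot\nabla Q+L\vartheta_\xi .
\]
\end{lemma}

\begin{proof}
The tensor $\mathsf b:=\xi\cdot\nabla\mathsf m$ is linear in $y$. The vector field
\[
\Xi_i:=\tfrac14\sum_{j,k}(\pa_j\mathsf b_{ik}+\pa_k\mathsf b_{ij}-\pa_i\mathsf b_{jk})y_jy_k
\]
satisfies $\pa_i\Xi_j+\pa_j\Xi_i=\mathsf b_{ij}$. The invariance of the Laplacian under changes of coordinates gives $[\xi\cdot\nabla,\Delta'_{\mathsf m}]=\Delta'_{\mathsf b}=[\Xi,\Delta]$. Hence $[\cB,\xi\cdot\nabla]=(\mathsf R\xi)\cdot\nabla+[\Xi,\Delta]$. Since $[\Xi,\Delta]Q=\Xi(V'(Q))-\Delta\Xi Q=L(\Xi Q)$, we can take $\vartheta_\xi:=\Xi Q$.
\end{proof}

\begin{proposition}\label{approx}{\bf (Approximate solution)}
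For every $n\ge3$ there is a function $u_*$, smooth on $\cM$ and in $\e>0$, equal to $Q_\infty$ outside the tube, with
\[
u_*=Q(y)+O_\cS(\e),\qquad \e^2F(u_*)=O_\cS(\e^n).
\]
\end{proposition}

\begin{proof}
We look for $u_*=\chi_0v+(1-\chi_0)Q_\infty$, where $v$ is a finite sum $Q+\sum_{j\ge1}\e^jv_j$ with $v_j\in\cS$. The cut-off produces errors $O_\cS(\e^k)$ for every $k$. So it suffices to make the formal series $\mathcal F(v):=-\e^2\Box_gv+V'(v)$, whose coefficients are in $\cS$, vanish to order $n$.

We have $\Pi_0\cB Q=0$: for $d\ge2$ because $\cB Q$ is even, and for $d=1$ because $\int yQ'^2=0$. Thus $v=Q-\e^2L^{-1}\cB Q$ settles the case $n=3$.

Suppose that $\mathcal F(v)=\e^nf+O(\e^{n+1})$ with $n\ge3$, and write $\Pi_0f=\zeta(s)\cdot\nabla Q$. For a Killing field $X$ we have
\begin{equation}\label{Xu}
\e Xu_*=X^\perp\cdot\nabla Q+O_\cS(\e).
\end{equation}
The leading order of \eqref{noether} therefore reads $\int\zeta\cdot X^\perp ds=0$. By nondegeneracy $\zeta$ is orthogonal to $\ker J$, so there is $\xi$ with $J\xi=-\zeta$.

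Let $\tilde v(s,y):=v(s,y+\e^{n-2}\xi(s))$, expanded in powers of $\e$. This shift commutes with $\Delta$ and with $V'$. By \eqref{box}, Lemma \ref{jac} and the inequality $2n-2\ge n+1$,
\[
\mathcal F(\tilde v)=\e^n\tilde f+O(\e^{n+1}),\qquad
\tilde f:=f+(J\xi)\cdot\nabla Q+L\vartheta_\xi .
\]
Since $\Pi_0\tilde f=0$, the series $\tilde v-\e^nL^{-1}\tilde f$, truncated at order $n$, has error $O(\e^{n+1})$.
\end{proof}

\section{Solution of the $(P)$-equation}\label{sec:P}

From now on $T$ belongs to the set $\mathcal T$ of Definition \ref{adm} below. We fix
\[
\tau:=15\cdot1801+1,\qquad \beta:=2\tau+3,
\]
and take $u_*$ from Proposition \ref{approx} with $n=2r\beta+4$. No attempt is made to optimize exponents. The parameter $\mu$ ranges in $I:=[\mu_0,2\mu_0]$, with $\mu_0$ large.

Choose Killing fields $X_1,\dots,X_m$ whose normal parts $\xi_a$ form an orthonormal basis of $\ker J$ in $L^2(ds)$. Set
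\[
e_a:=\e^{-d/2}\alpha^2\chi_0\,\xi_a\cdot\nabla Q(y),\qquad
\Theta w:=\sum_a\la w,e_a\ra e_a .
\]
Then $u=u_*+w$ solves \eqref{main} provided that
\[
\Phi(w):=F(u_*+w)+\Theta w=0\quad(P),\qquad\qquad
\la w,e_a\ra=0,\ \ 1\le a\le m\quad(Q).
\]
The linearized operator is
\[
\cL(w)=\pa_t^2+\cH+W+\Theta,\qquad W:=\mu\alpha^2V''(u_*+w).
\]

Let $Z:=L^2(\cM)$, with product $\la\cdot,\cdot\ra$ and norm $\|\cdot\|$, and let $Y:=C(\T;H^2\cap H^1_0(\Sigma))$. Recall that $H^2(\Sigma)\subset C^{1/2}(\Sigma)$, since $d\le3$. We expand $w=\sum_lw_l\,e^{i\om lt}$ and denote by $P_M$ the projector on $|l|\le M$. We say that $w$ has {\it degree at most $M$} if $P_Mw=w$. For $C^1$ functions of $\mu$ we put
\[
|w|_Y:=\sup_\mu\big(\|w\|_Y+\|\pa_\mu w\|_Y\big),
\]
and we define $|\cdot|_Z$ likewise.

The derivative $\pa_\mu$ is taken at a fixed point of $\cM$, so that $\mu\pa_\mu=\frac12(y\cdot\nabla-\e\pa_\e)$ in the tube. Hence
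\begin{equation}\label{ustar}
\|\pa_t^p(\mu\pa_\mu)^iu_*\|_{L^\infty}+\|\pa_t^p(\mu\pa_\mu)^ie_a\|\le C_p\e^{-p},\qquad i=0,1 .
\end{equation}

The iteration uses three properties.
\begin{itemize}
\item {\bf(P1) (Taylor estimate)} If $|w|_Y,|w'|_Y,|h|_Y\le1$, then
\[
|\Phi(w'+h)-\Phi(w')-\cL(w)h|_Z\le C\mu_0\big(|w'-w|_Y+|h|_Y\big)|h|_Y .
\]
\item {\bf(P2) (High frequencies)} If $|w|_Y\le1$, $w$ has degree at most $M$, and $M'\ge M\ge\mu_0$, then $|(1-P_{M'})\Phi(w)|_Z\le C_p\,\mu_0(M/M')^p$ for every $p$.
\end{itemize}
Property (P1) is Taylor's formula. For (P2), note that $(\pa_t^2+\cH)w$ has degree at most $M$. By Bernstein's inequality and Proposition \ref{approx}, the $p$-th time derivative of the other terms of $\Phi(w)$, and of their $\mu$-derivatives, is $O(\mu_0M^p)$.

\begin{definition}
A {\it stage} is a triple $(N,\cI,w)$, where $N\ge\mu_0^2$ is an integer, $\cI\subset I$ is a union of at most $N$ disjoint closed intervals, and $w\in C^1(\cI;Y)$ has degree at most $N$ and satisfies $|w|_Y\le\mu_0^{-2}$.
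\end{definition}

\begin{itemize}
\item {\bf(P3) (Approximate inverse)} Let $\mu_0$ be large, let $(N,\cI,w)$ be a stage, and let $N^{1800}\le M\le N^{1801}$. There is a union $\cI_M\subset\cI$ of at most $M^6$ closed intervals, with $\meas(\cI\setminus\cI_M)\le N^{-2}$, and there are linear operators $R(\mu)$, $\mu\in\cI_M$, with the following property. If $f$ has degree at most $M/2$ and is $C^1$ on a subinterval of $\cI_M$, then $Rf$ has degree at most $4M$, and on that subinterval
\[
|Rf|_Y\le M^{15}|f|_Z,\qquad |\cL(w)Rf-f|_Z\le N^{-2}|f|_Z .
\]
\end{itemize}
The proof of (P3) occupies section \ref{sec:lin}.

\subsection{The Nash--Moser scheme}

\begin{lemma}\label{step}{\bf (Inductive step)}
For every integer $k\ge\beta$ there is $N(k)$, independent of $\mu_0$, with the following property. Let $(N,\cI,w)$ be a stage with $N\ge N(k)$ and $\varrho:=|\Phi(w)|_Z\le N^{-\beta}$. Then there are a union $\cI'\subset\cI$ of at most $N^\tau$ closed intervals and $w'\in C^1(\cI';Y)$ of degree at most $N^\tau$ such that
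\[
\meas(\cI\setminus\cI')\le N^{-1},\qquad |w'-w|_Y\le N^\tau(\varrho+N^{-k}),\qquad |\Phi(w')|_Z\le N^{-k}.
\]
\end{lemma}

\begin{proof}
Put $M_j:=N^{1800+j/k}$. For $1\le j\le k$ apply (P3), always at the same $w$, with $M=M_j$, and call $R_j$ the resulting operator. Let $\cI':=\bigcap_j\cI_{M_j}$, with isolated points discarded. It has at most $kN^{6\cdot1801}\le N^\tau$ components, and the lost measure is at most $kN^{-2}\le N^{-1}$. Define
\[
w^0:=w,\qquad w^j:=w^{j-1}-R_jP_{M_j/2}\Phi(w^{j-1}),\qquad \varrho_j:=|\Phi(w^j)|_Z .
\]
Then $w^j$ has degree at most $4M_j$, and $|w^j-w^{j-1}|_Y\le N^{\tau-1}\varrho_{j-1}$.

Suppose that $|w^{j-1}-w|_Y\le2N^{\tau-\beta}$ and $\varrho_{j-1}\le N^{-\beta}$. By (P2), (P3) and (P1), for $N$ large,
\[
\varrho_j\le C_p\,\mu_0(8N^{-1/k})^p+N^{-2}\varrho_{j-1}+C\mu_0N^{2\tau-1-\beta}\varrho_{j-1}
\le N^{-k-1}+N^{-1}\varrho_{j-1},
\]
where we chose $p=k(k+3)$. By induction $\varrho_j\le N^{-j}\varrho+2N^{-k-1}$ and $|w^j-w|_Y\le N^\tau(\varrho+N^{-k})$. These bounds imply the two assumptions at the next index. We take $w':=w^k$.
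\end{proof}

\begin{proposition}\label{solP}{\bf (Solution of the $(P)$-equation)}
For $\mu_0$ large there is a closed set $\cI_\infty\subset I$, with $\meas(I\setminus\cI_\infty)\le2\mu_0^{-r}$, such that for $\mu\in\cI_\infty$ the $(P)$-equation has a solution $w\in C^\infty(\cM)$, vanishing on $\pa\cM$, with
\begin{equation}\label{wsmall}
\|w\|_Y+\|\pa_tw\|_Y\le C\mu_0^{-3r}.
\end{equation}
\end{proposition}

\begin{proof}
Start with $N_0:=\lceil\mu_0^r\rceil$, $\cI_0:=I$ and $w_0:=0$. By the choice of $n$, $|\Phi(0)|_Z\le N_0^{-\beta}$. Put $N_{i+1}:=N_i^\tau$. For $\mu_0$ large we can choose integers $k_i\ge\tau\beta$, tending to infinity, with $N(k_i)\le N_i$. Lemma \ref{step} then gives successively $\cI_i$ and $w_i$ with
\[
|\Phi(w_{i+1})|_Z\le N_{i+1}^{-k_i/\tau}\le N_{i+1}^{-\beta},\qquad
|w_{i+1}-w_i|_Y\le2N_i^{-\tau-3}.
\]
The second bound shows that every $(N_i,\cI_i,w_i)$ is a stage. Let $\cI_\infty:=\bigcap_i\cI_i$. The lost measure is at most $\sum_iN_i^{-1}\le2\mu_0^{-r}$.

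The increment $w_{i+1}-w_i$ has degree at most $N_i^\tau$, so the limit $w$ satisfies \eqref{wsmall}. Since $k_i\to\infty$, Lemma \ref{step} also shows that the increment decays faster than every power of $N_i$. Hence $w_i\to w$ in $C^\infty(\T;H^2\cap H_0^1)$, and $\Phi(w)=0$. Elliptic regularity for $\cH$ improves $C^\infty(\T;H^j)$ to $C^\infty(\T;H^{j+2})$ for each $j\ge2$. Thus $w$ is smooth.
\end{proof}

\section{Analysis of the linearized problem: proof of (P3)}\label{sec:lin}

\subsection*{Step 1: Monotonicity in $\mu$}

Let $\cL_*:=\cL(0)$, $U:=V''(Q)$ and $U_1:=\frac12y\cdot\nabla U$. By Proposition \ref{approx},
\begin{equation}\label{dW}
\pa_\mu\big(\mu V''(u_*)\big)=U+U_1+O(\e)
\end{equation}
in the tube, and the left side equals $V''(Q_\infty)$ outside it. So it is bounded everywhere, and it is at least some $c_0>0$ outside a fixed region $\{|y|\le R_0\}$.

\begin{proposition}\label{mono}{\bf (Monotonicity)}
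For $\mu$ large and all $z\in Y$ of finite degree,
\[
\la(\pa_\mu\cL_*)z,z\ra\ge c\|z\|^2-C\|\cL_*z\|^2 .
\]
\end{proposition}

\begin{proof}
By density we may take $z$ smooth. The operator $\hat\cL:=\alpha^{-2}\cL_*$ is symmetric for $d\mathrm{vol}_g$. Put $f:=\hat\cL z$. The inequality is homogeneous, so in this proof norms on $\cM$ refer to the measure $\e^{-d-1}d\mathrm{vol}_g$.

In the tube we use the coordinates $(\sigma,y)=(s,x)/\e$. They take values in the flat manifold
\[
\mathcal Z:=\R^{1+d}\big/\big((\sigma+\ell/\e,y)\sim(\sigma,Oy)\big),
\]
whose $L^2$ product we denote by $(\cdot,\cdot)$. Our measure is $\jmath\,d\sigma dy$ with $\jmath=1+O(\e^2|y|^2)$, and
\begin{equation}\label{flat}
\jmath\,\big(-\e^2\Box_g+V''(u_*)\big)=\cL_\flat+\cE,\qquad \cL_\flat:=\pa_\sigma^2+L .
\end{equation}
Here $\cE$ is a symmetric second order operator in $(\pa_\sigma,\nabla)$. Its coefficients and all their derivatives are $O(\e\la y\ra^2)$. We regard $z^\flat:=\chi_0z$ as a function on $\mathcal Z$.

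{\it Negative modes.} On the range of $\Pi_-$ we have $\cL_\flat\le-c(1-\pa_\sigma^2)$. Hence $\varphi:=\cL_\flat^{-1}\Pi_-z^\flat$ satisfies $\|\la y\ra^p\varphi\|_{H^2}\le C_p\|\Pi_-z^\flat\|$ for all $p$. By \eqref{flat} and the boundedness of $\Theta$,
\[
\big\|\e^2\hat\cL(\chi_0\varphi)-\chi_0\Pi_-z^\flat\big\|\le C\e\|\Pi_-z^\flat\| .
\]
Pairing with $z$ and using the symmetry of $\hat\cL$, we get
\begin{equation}\label{neg}
\|\Pi_-z^\flat\|\le C\big(\e^2\|f\|+\e\|z\|\big).
\end{equation}

{\it Zero modes.} Write $\Pi_0z^\flat=\zeta(s)\cdot\nabla Q$. Let $\Pi_J$ be the projector on $\ker J$ and put $\xi:=(J+\kappa\Pi_J)^{-1}\zeta$, so that $\|\xi\|_{H^2(ds)}\le C\|\zeta\|_{L^2(ds)}$. We use the test function
\[
\varphi:=\chi_0\big(\xi\cdot\nabla u_*-\e^2\vartheta_\xi\big).
\]
Differentiating the equation for $u_*$ and using \eqref{box},
\[
\big(-\Box_g+\mu V''(u_*)\big)(\xi\cdot\nabla u_*)
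=\xi\cdot\nabla\big(\alpha^{-2}F(u_*)\big)+[\pa_s^2+\cB+\e\mathcal R_\e,\ \xi\cdot\nabla]u_* .
\]
By Lemma \ref{jac} the right side is $(J\xi)\cdot\nabla Q+L\vartheta_\xi$, up to an error bounded by $C_p\e(|\xi|+|\dot\xi|+|\ddot\xi|)\la y\ra^{-p}$. The term $-\e^2\vartheta_\xi$ cancels $L\vartheta_\xi$, with an error of the same type. Finally $\alpha^{-2}\Theta\varphi$ equals $\kappa(\Pi_J\xi)\cdot\nabla Q$, up to an error $C_p\e\|\xi\|_{L^2(ds)}\la y\ra^{-p}$. Therefore
\[
\|\hat\cL\varphi-\chi_0\Pi_0z^\flat\|\le C\e\|\Pi_0z^\flat\|,\qquad \|\varphi\|\le C\|\Pi_0z^\flat\| .
\]
Pairing with $z$ gives
\begin{equation}\label{zero}
\|\Pi_0z^\flat\|\le C\big(\|f\|+\e\|z\|\big).
\end{equation}

{\it The remaining modes.} Let $\Pi:=\Pi_0+\Pi_-$ and let $\eta>0$. Lemma \ref{dil} in the Appendix gives a cut-off $\chi(y)$, equal to $1$ on as large a ball as we wish, and a bounded operator $\cA$, such that
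\begin{equation}\label{comm}
\big((U+U_1)\chi z,\chi z\big)+2(\cL_\flat z,\cA z)\ge c_1\|\chi z\|^2-C_1\|\Pi\chi z\|^2-\eta\|z\|^2 .
\end{equation}
The constants $c_1,C_1$ do not depend on $\eta$ or $\chi$. We take the ball so large that it contains $\{|y|\le R_0\}$ and that $\|\Pi(\chi z-z^\flat)\|\le\eta\|z\|$.

By \eqref{flat}, $\cL_\flat z=\e^2\jmath(f-\alpha^{-2}\Theta z)-\cE z$ on the support of $\chi$. The second part of Lemma \ref{dil} then gives
\[
|(\cL_\flat z,\cA z)|\le C_\eta\big(\e^2\|f\|\|z\|+\e\|z\|^2\big).
\]
By \eqref{dW}, and since $\|\pa_\mu\Theta\|\le C/\mu$, the normalized form $\la(\pa_\mu\cL_*)z,z\ra$ is at least
\[
\big((U+U_1)\chi z,\chi z\big)+c_0\big\|(1-\chi^2)^{1/2}z\big\|^2-C_\eta\e\|z\|^2 .
\]
We insert \eqref{comm}, \eqref{neg} and \eqref{zero}. The claim follows by choosing first $\eta$ and then $\e$ small.
\end{proof}

\subsection*{Step 2: Analysis of the small divisors}

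The operator $\cH$, with Dirichlet conditions, is self-adjoint on $L^2(\Sigma,\alpha^{-1}d\mathrm{vol}_{g_\Sigma})$. Let $\lambda_j^2$ be its eigenvalues, repeated according to multiplicity.

\begin{definition}\label{adm}{\bf (Admissible periods)}
We say that $T\in\mathcal T$ if, for every sufficiently large integer $b$ and every $M\in[b^{600},b^{601}]$, there is an integer $M'\in[M,4M]$ with the following two properties. Put $K:=b^{20}$, and let $E_l$ be the spectral projector of $\cH$ on $[\om^2l^2-K,\om^2l^2+K]$.
\begin{itemize}
\item[(A1)] At most $b^5$ pairs $(l,j)$ satisfy $M'-b\le l\le M'$ and $|\lambda_j^2-\om^2l^2|\le b$.
\item[(A2)] $\|E_l\,\phi\,E_{l'}\|\le K^{-1}\|\phi\|_{C^{1/2}}$ for all distinct $l,l'\in[M'-b,M']$ and all $\phi\in C^{1/2}(\Sigma;\mathbb C)$.
\end{itemize}
\end{definition}

Lemma \ref{ae} in the Appendix shows that $\mathcal T$ has full measure.

Let $(N,\cI,w)$ and $M$ be as in (P3), and write $\cL:=\cL(w)$. Take $b:=N^3$ and the corresponding $M'$. Since $|w|_Y\le\mu_0^{-2}$, we have, in operator norm,
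\begin{equation}\label{close}
\|\cL-\cL_*\|+\|\pa_\mu(\cL-\cL_*)\|\le C\mu_0^{-1}.
\end{equation}
Expand $W=\sum_kW_ke^{i\om kt}$. By \eqref{ustar} and Bernstein's inequality, $\pa_t^pW$ and $\pa_t^p\pa_\mu W$ are $O(\mu_0N^p)$ in $L^\infty$. Consequently
\begin{equation}\label{band}
\cL=D+W'+P_{N^2}\Theta P_{N^2}+O(N^{-\infty}),
\end{equation}
where
\[
D:=\pa_t^2+\cH+W_0,\qquad W':=\sum_{0<|k|\le N^2}W_ke^{i\om kt}.
\]
The remainder in \eqref{band} and its $\mu$-derivative are $O(N^{-\infty})$ in operator norm. The operator $D$ acts on the $l$-th Fourier coefficient as $D_l:=\cH+W_0-\om^2l^2$. We also have
\[
\|W'\|_{L^\infty}+\|W_k\|_{L^\infty}\le C\mu_0,\qquad \|W_k\|_{C^{1/2}}\le C\mu_0^2\le CN .
\]

For $1\le i\le N$ define the layers
\[
S_i:=\{l:\ M'-iN^2\le|l|\le M'\},
\]
and denote by $z_{S_i}$ the corresponding part of the Fourier series of $z$.

\begin{lemma}\label{diag}{\bf (Inversion of $D$ on the layers)}
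There is a union $\cI^\circ\subset\cI$ of at most $b^6$ closed intervals, with $\meas(\cI\setminus\cI^\circ)\le CN^{-5}$, on which $\|D_l^{-1}\|\le b^7$ for all $l\in S_N$.
\end{lemma}

\begin{proof}
The curve $q$ is a nonconstant solution of an autonomous second order equation. So its velocity and acceleration never vanish together. It follows that the time spent by $q$ in a ball of radius $O(\e)$ tends to $0$ with $\e$, uniformly in the centre of the ball. For each point of $\Sigma$, the set of times at which it lies in $\{|y|\le R_0\}$ thus has uniformly small measure. By \eqref{dW} and the bound on $|w|_Y$, the time average satisfies $\pa_\mu W_0\ge c>0$ on $\Sigma$.

By the min-max principle, the eigenvalues $\Lambda_j(\mu)$ of $\cH+W_0$ increase with slope at least $c$ on each component of $\cI$. Moreover $|\Lambda_j-\lambda_j^2|\le C\mu_0\le b/2$. So the inequality $|\Lambda_j-\om^2l^2|<b^{-7}$ can hold only for the pairs counted in (A1). For each such pair it holds on at most one interval, of length at most $Cb^{-7}$, in each of the at most $N$ components. We remove these intervals.
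\end{proof}

\begin{lemma}\label{decay}{\bf (Decay across the layers)}
Let $\mu\in\cI^\circ$, let $z$ have degree at most $M'$, and put $f:=P_{M'}\cL z$. For all positive integers $i,p$ with $i+2p\le N$,
\begin{equation}\label{dec}
\|z_{S_i}\|\le4b^{15}\|f_{S_{i+2p}}\|+C_pN^{-p}\|z\| .
\end{equation}
Moreover
\begin{equation}\label{leak}
(1-P_{M'})\cL z=(1-P_{M'})W'z_{S_1}+O(N^{-\infty})\|z\| .
\end{equation}
\end{lemma}

\begin{proof}
For $l\in S_N$,
\[
\|(1-E_l)D_l^{-1}\|\le K^{-1}\|(D_l-W_0)D_l^{-1}\|\le b^8/K,
\]
and the same bound holds for the adjoint. Let $l,l'\in S_N$ with $0<|l-l'|\le N^2$. They have the same sign, so (A2) applies and gives
\[
\|D_l^{-1}W_{l-l'}D_{l'}^{-1}\|\le b^{14}\|E_lW_{l-l'}E_{l'}\|+C\mu_0b^{15}/K\le b^{16}/K=b^{-4}.
\]
Summing over $l-l'$, we find that $D^{-1}W'D^{-1}$, restricted to $S_N$, has norm at most $b^{-3}$.

By \eqref{band},
\[
z_{S_i}=D^{-1}\big(f-W'z_{S_{i+1}}\big)_{S_i}+O(N^{-\infty})\|z\| .
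\]
We substitute in this identity the same identity with $i+1$ in place of $i$. Since $\|W'\|_{L^\infty}\le b$, the result is
\[
\|z_{S_i}\|\le b^{-2}\|z_{S_{i+2}}\|+2b^{15}\|f_{S_{i+1}}\|+O(N^{-\infty})\|z\| .
\]
Iterating $p$ times proves \eqref{dec}. Formula \eqref{leak} follows directly from \eqref{band}.
\end{proof}

\subsection*{Step 3: Inversion of the truncated operator}

The operator $\cL_{M'}:=P_{M'}\cL P_{M'}$ on $P_{M'}Z$ is self-adjoint and bounded below, and it has compact resolvent. It is a bounded $C^1$ perturbation, of norm $O(\mu_0)$, of $\pa_t^2+\cH$. Let $\nu_1(\mu)\le\nu_2(\mu)\le\dots$ be its eigenvalues. By the min-max principle and Weyl's bound, at most $CM^4$ of them can take a value in $[-1,1]$ for some $\mu$.

Let $\mu\in\cI^\circ$, and suppose that $\cL_{M'}z=\nu z$ with $\|z\|=1$ and $|\nu|\le M^{-6}$. Lemma \ref{decay} gives $\|\cL z\|\le N^{-1}$. By \eqref{close} and Proposition \ref{mono},
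\[
\la(\pa_\mu\cL)z,z\ra\ge c/2 .
\]
Each $\nu_j$ is Lipschitz on each component of $\cI^\circ$. Where it is differentiable, its derivative is $\la(\pa_\mu\cL)z,z\ra$ for some unit eigenvector $z$. This is first order perturbation theory for a possibly multiple eigenvalue \cite[Ch.~II, \S5]{Ka}.

Hence, in each component of $\cI^\circ$, the set $\{|\nu_j|<M^{-6}\}$ is a single interval of length at most $CM^{-6}$. We remove all these intervals and call the remainder $\cI_M$. Since $b^6\le M$, it has at most $CM^5\le M^6$ components, and
\[
\meas(\cI\setminus\cI_M)\le CN^{-5}+CM^{-1}\le N^{-2}.
\]
On $\cI_M$ we define $R:=\cL_{M'}^{-1}$, so that $\|R\|\le M^6$ and $\|\pa_\mu R\|\le CM^{12}$.

\medskip\noindent{\sc End of the proof of (P3).}
Let $f$ have degree at most $M/2$, and let $h:=Rf$. Then
\begin{equation}\label{hh}
\cL_{M'}h=f,\qquad \cL_{M'}\pa_\mu h=\pa_\mu f-P_{M'}(\pa_\mu\cL)h .
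\end{equation}
For $z$ of degree at most $4M$, elliptic regularity and the Cauchy--Schwarz inequality give
\[
\|z\|_Y\le CM^{1/2}\big(\|\cL_{M'}z\|+M^2\|z\|\big).
\]
Applying this to \eqref{hh}, we get $h\in C^1$ with values in $Y$ and $|h|_Y\le M^{15}|f|_Z$.

Since $f$ vanishes on $S_N$, \eqref{dec} shows that $h$ is $O(N^{-\infty})|f|_Z$ on $S_i$ for every fixed $i$. By \eqref{band}, the right side of the second equation in \eqref{hh} then has the same property. By \eqref{dec} again, so does $\pa_\mu h$. Finally $\cL h-f=(1-P_{M'})\cL h$. By \eqref{leak} and \eqref{band}, this function and its $\mu$-derivative are $O(N^{-\infty})|f|_Z$. This proves (P3). \qed

\section{Solution of the $(Q)$-equation}\label{sec:Q}

Let $\mu\in\cI_\infty$, let $w$ be given by Proposition \ref{solP}, and put $u_\e:=u_*+w$. The $(P)$-equation says that $F(u_\e)=-\sum_a\la w,e_a\ra e_a$. By \eqref{noether},
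\[
\sum_a\la w,e_a\ra\,\la e_a,X_{a'}u_\e\ra=0,\qquad 1\le a'\le m .
\]
By \eqref{Xu} and \eqref{wsmall},
\[
\e^{1-d/2}\la e_a,X_{a'}u_\e\ra=\kappa\delta_{aa'}+O(\e).
\]
This matrix is invertible for small $\e$. Hence the $(Q)$-equation holds, and $u_\e$ solves \eqref{main}.

The estimates in Theorem \ref{thm}-$(ii)$ follow from Proposition \ref{approx} and \eqref{wsmall}, because the distance from $q(t)$ in $\Sigma$ is at most $C\e|y|$ in the tube. Let $\mathcal C$ be the set of $\e$ such that $\e^{-2}$ belongs to one of the sets $\cI_\infty$ obtained with $\mu_0=2^j$, $j$ large. Summing the bounds of Proposition \ref{solP} over $j$ gives $(i)$. The proof of Theorem \ref{thm} is complete.

\subsection{Case of a closed geodesic on a surface}

Let $\alpha=1$, and let $q$ run through a closed geodesic of length $\ell_0$ at speed $v\in(0,1)$, so that $T=\ell_0/v$. The normal bundle of $\gamma$ is the sum of two parallel line bundles. On the first, which is normal to $q$ in $\Sigma$, the equation $J\xi=0$ is the Jacobi equation of the closed geodesic. By assumption it has no nonzero periodic solution. On the second it is $\ddot\xi=0$, whose periodic solutions are the multiples of $\pa_t^\perp$. So $\gamma$ is nondegenerate for every $v$, and $T\in\mathcal T$ for almost every $v$. This proves part 1) of Corollary \ref{cor}.

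\subsection{Case of a kink in an inhomogeneous medium}

Take $g=a(x)(-dt^2+dx^2)$. Timelike geodesics conserve $E=\sqrt{a(q)/(1-\dot q^2)}$. Along a family $q_E$ of periodic motions, the linearized equation has the independent solutions $\dot q_E$ and $\pa_Eq_E$, and
\[
\pa_Eq_E(t+T)=\pa_Eq_E(t)-T'(E)\,\dot q_E(t).
\]
So $\gamma$ is nondegenerate when $T'(E)\ne0$. Near such a value, $E\mapsto T(E)$ is a diffeomorphism, and hence $T(E)\in\mathcal T$ for almost every $E$. This proves part 2) of Corollary \ref{cor}.

\subsection{An example in dimension $3+1$}

Let $g=\alpha^2(-dt^2+g_{S^3})$. Suppose that $\alpha=1$ and $d\alpha=0$ along a great circle, and that the Hessian of $\alpha$ is negative definite in the directions normal to the circle. No symmetry of $\alpha$ is assumed. Uniform motion along the circle at speed $v$ is a geodesic. The operator $\mathsf R$ vanishes on $\pa_t^\perp$, and it equals $v^2/(1-v^2)+\operatorname{Hess}\alpha$ in the two other directions. For small $v$ the latter is negative definite, so $\gamma$ is nondegenerate. Theorem \ref{thm} thus applies for almost every small $v$.

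\section{Appendix}

We use the notation of Step 1 of section \ref{sec:lin}. On $\mathcal Z$ define, for $0<\delta\le1$,
\[
G:=\big(1-\delta^2(\pa_\sigma^2+\Delta)\big)^{-1},\qquad
A_0:=\tfrac12\big(y\cdot\nabla+\tfrac d2\big),\qquad
A_\delta:=\tfrac12(A_0G+GA_0).
\]
The operators $A_0$ and $A_\delta$ are skew-symmetric, and
\begin{equation}\label{ids}
[-\Delta,A_0]=-\Delta,\qquad [U,A_0]=-U_1,\qquad [G,A_0]=\delta^2\Delta G^2 .
\end{equation}

\begin{lemma}\label{dil}{\bf (Localized dilation)}
There are $\delta,c_1,C_1>0$ with the following property. For all $\eta,R>0$ there is a radial $\chi\in C_c^\infty(\R^d;[0,1])$, equal to $1$ for $|y|\le R$, such that \eqref{comm} holds with
\[
\cA:=\chi\big(A_\delta-\tfrac14G\big)\chi .
\]
Moreover $\|\cA\|\le C$ and $|(\cE z,\cA z)|\le C\e\|z\|^2$. Here $C$ depends on $\chi$, and none of the constants depends on $\e$.
\end{lemma}

\begin{proof}
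Let $v$ be smooth and compactly supported in $\mathcal Z$, and put $\tilde v:=G^{1/2}v$. The functional calculus gives
\begin{equation}\label{fc}
\|v\|+\|Gv\|_{H^1}\le2\|\tilde v\|_{H^1},\qquad
\|v-Gv\|+\|v-\tilde v\|\le2\delta\|\tilde v\|_{H^1}.
\end{equation}
Since $G$ commutes with $\pa_\sigma^2-\Delta$, the identities \eqref{ids} give
\begin{align*}
2(\cL_\flat v,A_\delta v)&=\|\nabla\tilde v\|^2-(U_1Gv,v)+(A_0[U,G]v,v),\\
-\tfrac12(\cL_\flat v,Gv)&=\tfrac12\|\pa_\sigma\tilde v\|^2-\tfrac12\|\nabla\tilde v\|^2-\tfrac12(Uv,Gv).
\end{align*}
We have $[U,G]=-\delta^2G[\Delta,U]G$, and $[\Delta,U]$ is a first order operator with exponentially decaying coefficients. Hence
\[
(A_0[U,G]v,v)=\delta^2\big([\Delta,U]Gv,\ A_0Gv+\delta^2\Delta G^2v\big)=O(\delta^2)\|\tilde v\|_{H^1}^2 .
\]
Adding these identities and using \eqref{fc}, we obtain
\[
\big((U+U_1)v,v\big)+2\big(\cL_\flat v,(A_\delta-\tfrac14G)v\big)
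=\tfrac12\|\pa_\sigma\tilde v\|^2+\tfrac12(L\tilde v,\tilde v)+O(\delta)\|\tilde v\|_{H^1}^2 .
\]
The essential spectrum of $L$ is positive, so
\[
(L\tilde v,\tilde v)\ge c\big(\|\tilde v\|^2+\|\nabla\tilde v\|^2\big)-C\|\Pi\tilde v\|^2 .
\]
By \eqref{fc}, if $\delta$ is fixed small enough, the sum above is at least $c_1\|v\|^2-C_1\|\Pi v\|^2$.

Now take $v:=\chi z$ and put $\psi:=(A_\delta-\frac14G)v$. Since $A_\delta=A_0G+\frac12\delta^2\Delta G^2$, we have $\|\la y\ra^{-1}\psi\|_{H^1}\le C_\delta\|v\|$. Also
\[
(\cL_\flat z,\cA z)=(\cL_\flat v,\psi)-(z,[\Delta,\chi]\psi).
\]
Choose $\chi(y)=\chi_1(\log\la y\ra/\log R')$, where $\chi_1\in C_c^\infty(\R;[0,1])$ equals $1$ on $[0,1]$. Then $\la y\ra(|\nabla\chi|+|\Delta\chi|)\le C/\log R'$. For $R'$ large the last term is at most $\frac\eta2\|z\|^2$ in modulus. This proves \eqref{comm}, and the bound on $\psi$ shows that $\cA$ is bounded.

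For the last assertion we may replace $\cE$ by $\tilde\chi\cE\tilde\chi$, where $\tilde\chi$ is a cut-off equal to $1$ near the support of $\chi$. Its coefficients are then compactly supported in $y$, and they are $O(\e)$ with all derivatives. We have
\[
(\cE z,\cA z)=([\chi,\cE]z,\psi)-\tfrac14(\cE v,Gv)+\tfrac12([\cE,A_\delta]v,v).
\]
The first two terms are $O(\e)\|z\|^2$ after an integration by parts. For the third we use $A_\delta=A_0G+\frac12\delta^2\Delta G^2$. The operator $\Delta G^2$ gains two derivatives, so its contribution is $O(\e)\|z\|^2$. It remains to bound
\[
[\cE,A_0G]=[\cE,A_0]G+\big(GA_0-\delta^2\Delta G^2\big)[G^{-1},\cE]G .
\]
Here $[\cE,A_0]$ and $[G^{-1},\cE]$ are differential operators of orders two and three, with compactly supported coefficients of size $O(\e)$. Each factor $G$ gains two derivatives. So this operator has norm $O(\e)$ on $L^2$.
\end{proof}

\begin{lemma}\label{ae}{\bf (Almost every period is admissible)}
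Under {\rm(H2)} the set $\mathcal T$ has full measure.
\end{lemma}

\begin{proof}
Let $\om$ range in a compact interval of $(0,\infty)$. It suffices to find $M'\in[M,2M]$ for each of the $O(\log b)$ powers of two $M\in[b^{600},2b^{601}]$. The exceptional sets found below have measure $O(b^{-5/2})$ for each $(b,M)$. The Borel--Cantelli lemma will then conclude the proof.

The interval $[M,2M]$ contains at least $M/(2b)$ disjoint {\it windows} of $b+1$ consecutive integers. For $l\in[M,2M]$ and $1\le\rho\le K$, the condition $|\lambda_j^2-\om^2l^2|\le\rho$ forces $\lambda_j\le CM$. It holds on a set of $\om$ of measure at most $C\rho/M^2$.

{\sc First case: $d\le2$.} By Weyl's bound, at most $CM^2$ indices $j$ satisfy $\lambda_j\le CM$. Let $n_1(\om)$ be the number of pairs $(l,j)$ with $l\in[M,2M]$ and $|\lambda_j^2-\om^2l^2|\le b$. Then $\int n_1\,d\om\le CMb$. Outside a set of measure $Cb^{-5/2}$ we have $n_1\le Mb^{7/2}$. In that case at most $Mb^{-3/2}$ windows violate (A1).

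Partition $\Sigma$ into at most $CK^8$ measurable sets $\Sigma_\nu$ of diameter at most $K^{-4}$. Let $\psi_j$ be orthonormal eigenfunctions of $\cH$, and put
\[
m_{jk}:=\sum_\nu\big|({\bf 1}_{\Sigma_\nu}\psi_j,\psi_k)\big|^2,\qquad\text{so that}\qquad \sum_km_{jk}=1 .
\]
Let $n_2(\om)$ be the sum of $m_{jk}$ over all $(l,l',j,k)$ with $l,l'\in[M,2M]$ and
\[
0<|l-l'|\le b,\qquad |\lambda_j^2-\om^2l^2|\le K,\qquad |\lambda_k^2-\om^2l'^2|\le K .
\]
Fix $j$, $k$ and $l-l'$. These conditions imply
\[
|\lambda_j-\om l|\le CK/M,\qquad |\lambda_j-\lambda_k-\om(l-l')|\le CK/M .
\]
The second inequality confines $\om$ to an interval of length $CK/M$. The first then leaves at most $CK$ values of $l$, and each of them contributes a set of $\om$ of measure at most $CK/M^2$. Therefore
\[
\int n_2\,d\om\le C\,M^2\cdot b\cdot K^2M^{-2}=CbK^2 .
\]
Outside a set of measure $CbK^2M^{-1/2}\le Cb^{-5/2}$ we have $n_2\le M^{1/2}$. In that case at most $M/(8b)$ windows contribute more than $8bM^{-1/2}$ to $n_2$.

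For large $b$ some window belongs to neither of the two bad classes. Let $l\ne l'$ lie in it. We approximate $\phi$ by a constant on each $\Sigma_\nu$ and use the Cauchy--Schwarz inequality:
\begin{align*}
\|E_l\phi E_{l'}\|&\le\|\phi\|_{C^{1/2}}\Big(K^{-2}+\sum_\nu\|E_l{\bf 1}_{\Sigma_\nu}E_{l'}\|_{HS}\Big)\\
&\le\|\phi\|_{C^{1/2}}\big(K^{-2}+CK^4b^{1/2}M^{-1/4}\big).
\end{align*}
Since $K=b^{20}$ and $M\ge b^{600}$, this gives (A2).

{\sc Second case: the sphere.} Multiplication by $\alpha$ conjugates $\cH$ to $-\Delta_{S^3}+\alpha^{-1}\Delta_{S^3}\alpha$. So the spectrum of $\cH$ lies within a bounded distance of the squares of the integers. Let $n_3(\om)$ be the number of $l\in[M,2M]$ with $E_l\ne0$. Then $\int n_3\,d\om\le CM\cdot M\cdot KM^{-2}=CK$. Outside a set of measure $CKM^{-1/2}\le Cb^{-5/2}$ we have $n_3\le M^{1/2}$. Then $E_l=0$ throughout some window, and (A1) and (A2) hold trivially there.
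\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} D. Bambusi, A. Maspero, {\it Freezing of energy of a soliton in an external potential}, Comm. Math. Phys. 344, 155--191, 2016.

\bibitem{BB1} M. Berti, P. Bolle, {\it Cantor families of periodic solutions for completely resonant nonlinear wave equations}, Duke Math. J. 134, 359--419, 2006.

\bibitem{BB2} M. Berti, P. Bolle, {\it Sobolev quasi-periodic solutions of multidimensional wave equations with a multiplicative potential}, Nonlinearity 25, 2579--2613, 2012.

\bibitem{BBP} M. Berti, P. Bolle, M. Procesi, {\it An abstract Nash--Moser theorem with parameters and applications to PDEs}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27, 377--399, 2010.

\bibitem{Bo} J. Bourgain, {\it Construction of periodic solutions of nonlinear wave equations in higher dimension}, Geom. Funct. Anal. 5, 629--639, 1995.

\bibitem{CW} W. Craig, C. E. Wayne, {\it Newton's method and periodic solutions of nonlinear wave equations}, Comm. Pure Appl. Math. 46, 1409--1498, 1993.

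\bibitem{DJM} M. del Pino, R. L. Jerrard, M. Musso, {\it Interface dynamics in semilinear wave equations}, Comm. Math. Phys. 373, 971--1009, 2020.

\bibitem{Je} R. L. Jerrard, {\it Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space}, Anal. PDE 4, 285--340, 2011.

\bibitem{JFGS} B. L. G. Jonsson, J. Fr\"ohlich, S. Gustafson, I. M. Sigal, {\it Long time motion of NLS solitary waves in a confining potential}, Ann. Henri Poincar\'e 7, 621--660, 2006.

\bibitem{Ka} T. Kato, {\it Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{Ku} S. Kuksin, {\it Analysis of Hamiltonian PDEs}, Oxford University Press, 2000.

\bibitem{Kw} M. K. Kwong, {\it Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105, 243--266, 1989.

\bibitem{MM} A. Malchiodi, M. Montenegro, {\it Boundary concentration phenomena for a singularly perturbed elliptic problem}, Comm. Pure Appl. Math. 55, 1507--1568, 2002.

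\bibitem{MaM} F. K. Manasse, C. W. Misner, {\it Fermi normal coordinates and some basic concepts in differential geometry}, J. Math. Phys. 4, 735--745, 1963.

\bibitem{MS} D. W. McLaughlin, A. C. Scott, {\it Perturbation analysis of fluxon dynamics}, Phys. Rev. A 18, 1652--1680, 1978.

\bibitem{Mo} E. Mourre, {\it Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78, 391--408, 1981.

\bibitem{PR} F. Pacard, M. Ritor\'e, {\it From constant mean curvature hypersurfaces to the gradient theory of phase transitions}, J. Differential Geom. 64, 359--423, 2003.

\bibitem{St1} D. M. A. Stuart, {\it Perturbation theory for kinks}, Comm. Math. Phys. 149, 433--462, 1992.

\bibitem{St2} D. M. A. Stuart, {\it The geodesic hypothesis and non-topological solitons on pseudo-Riemannian manifolds}, Ann. Sci. \'Ecole Norm. Sup. 37, 312--362, 2004.

\bibitem{St3} D. M. A. Stuart, {\it Geodesics and the Einstein nonlinear wave system}, J. Math. Pures Appl. 83, 541--587, 2004.

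\bibitem{Ta} M. Taylor, {\it Traveling wave solutions to NLS and NLKG equations in non-Euclidean settings}, Houston J. Math. 42, 143--165, 2016.

\bibitem{We} M. I. Weinstein, {\it Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16, 472--491, 1985.

\bibitem{Ya} S. Yang, {\it On the geodesic hypothesis in general relativity}, Comm. Math. Phys. 325, 997--1062, 2014.

\end{thebibliography}
\end{document}
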